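\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Standing Hypothesis}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\coLie}{\mathrm{coLie}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\BAR}{\mathrm{Bar}}

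\title{Linear syzygies in Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Positselski conjectured that the mod-$p$ Galois cohomology of a field containing a primitive $p$\textsuperscript{th} root of unity is Koszul: the minimal free resolution of $\F_p$ over it is linear. The Bloch--Kato conjecture gives the linearity of the first two steps. We prove the linearity of the first $n$ steps for every field of characteristic $\ell>0$, provided that $\ell$ has order at least $n^2$ modulo $p$. For given $\ell$ and $n$, this excludes finitely many primes, independently of the field. We prove a corresponding statement for the ideal of Steinberg relations. In arbitrary characteristic, we show that the cohomology of every pro-$p$ absolute Galois group is Koszul in weights below $\sqrt p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
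\subsection{Motivation}
By the theorem of M.~Rost and V.~Voevodsky \cite{Voe}, formerly the Bloch--Kato conjecture, the mod-$p$ Galois cohomology of a field with enough roots of unity has generators of degree $1$ and relations of degree $2$. The next question is to describe the relations among these relations, and the higher syzygies. Following his work with A.~Vishik \cite{PV}, L.~Positselski conjectured that they are all linear, so that Galois cohomology is a Koszul algebra in the sense of S.~Priddy \cite{Pri}. He also made the stronger conjecture that the ideal of Steinberg relations has a linear resolution over the exterior algebra, and he related it to Bogomolov's freeness conjecture (see \cite{Pos05,Pos14}).

Koszulity is known for local and global fields \cite{Pos14}, for Galois groups of elementary type \cite{MPQT}, and for Galois groups with few relations \cite{Qua}. For groups of elementary type, J.~Min\'a\v{c}, M.~Palaisti, F.~W.~Pasini and N.~D.~T\^an \cite{MPPT} established several enhanced forms of it. All these results depend on an explicit description of the cohomology algebra. No such description is available for a general field, for instance for the function field of a variety of large dimension.

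In this paper we obtain linear syzygies without describing the algebra. We produce them from the symbols of multiple polylogarithms, and we use algebraic $K$-theory to show that there are no others.

\subsection{Notation and results}
We write $k=\F_p$ and $k_*(F)=K^M_*(F)/p$ for the mod-$p$ Milnor $K$-theory of a field $F$. The class of $a\in F^\times$ is $[a]\in k_1(F)$, and we set $[0]=0$.

\begin{ass}
The prime $p$ is odd, and $F$ contains a primitive $p$\textsuperscript{th} root of unity, which we fix.
\end{ass}

Thus $k_*(F)\cong H^\bullet(G_F,\F_p)\cong H^\bullet(G_F(p),\F_p)$. We do not assume that $G_F(p)$ is finitely generated. Let $\Lambda(F)$ be the exterior algebra on $k_1(F)$, and let $J(F)$ be the kernel of $\Lambda(F)\to k_*(F)$. In $\Tor_{i,j}$, the index $i$ is the homological degree and $j$ is the internal degree, which we call the \emph{weight}. Positselski's two conjectures are the statements
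\begin{align}
\Tor^{k_*(F)}_{i,j}(k,k)&=0\quad\text{for } j\neq i,\label{eq:K}\\
\Tor^{\Lambda(F)}_{i,j}(J(F),k)&=0\quad\text{for } j\neq i+2.\label{eq:MK}
\end{align}
Quadraticity is the case $i\le2$ of \eqref{eq:K}.

\begin{thmA}
Let $F$ be any field of characteristic $\ell>0$, and let $n\geq3$. Suppose that the multiplicative order of $\ell$ modulo $p$ is at least $n^2$. Then \eqref{eq:K} holds for all $i\le n$, and \eqref{eq:MK} holds for all $i\le n-3$, in every weight $j$.
\end{thmA}
This is proved in Subsection \ref{ssec:proofA}. The exceptional primes are the divisors of $\prod_{0<e<n^2}(\ell^e-1)$. So, in each positive characteristic and each homological degree, both conjectures are true for all fields and almost all $p$.

\begin{thmB}
Let $F$ be a field, of any characteristic, such that $G_F$ is a pro-$p$ group. Then \eqref{eq:K} and \eqref{eq:MK} hold in all weights $j<\sqrt p$.
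\end{thmB}
This is proved in Section \ref{sec:low}. It applies to the Sylow $p$-subgroups of the absolute Galois group of any field of characteristic not $p$, which is the setting of \cite{PV}.

The third result holds for every odd prime. We call a field \emph{polylogarithmic in weight $j$} if $\Tor_{j,j}^{k_*(F)}(k,k)$ comes from configurations of points on the affine line (Definition \ref{def:poly}). This is a mod-$p$ form of A.~Goncharov's conjecture that multiple polylogarithms account for all mixed Tate motives.

\begin{thmC}
Let $F$ be infinite. Suppose that every field containing $F$ is polylogarithmic in weights $\le n$. Then \eqref{eq:K} holds for all $i\le n$ and all $j$.
\end{thmC}
This is proved in Subsections \ref{ssec:milnor} and \ref{ssec:simplex}. It reduces the Koszulity conjecture to a statement about the diagonal part of $\Tor$ alone.

The proof of Theorem A has three steps. In Section \ref{sec:poly} we show that polylogarithms of weight $\geq2$ form a cofree Lie coalgebra, in a range. This is an analogue of Goncharov's freeness conjecture \cite{Gon94}, and it is where the Frobenius endomorphism is used. In Sections \ref{sec:rank} and \ref{sec:low} we use the rank filtration of $K$-theory to show that this Lie coalgebra computes Galois cohomology in low weights. Theorem C then removes the restriction on the weight.

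We do not prove the full conjectures. For a fixed prime $p$ our arguments control finitely many steps of the resolutions, and in characteristic $0$ they require $F$ to contain roots of its elements.

\section{Koszulity and Lie coalgebras}\label{sec:prelim}
\subsection{The quadratic dual}
Let $A$ be a connected graded-commutative $k$-algebra, not necessarily of finite type. We abbreviate $T_{i,j}(A)=\Tor^A_{i,j}(k,k)$. This is the $i$\textsuperscript{th} homology of the weight $j$ part $\BAR_j(A)$ of the reduced bar complex. The diagonal
\[
\cH(A)=\bigoplus_jT_{j,j}(A)\subseteq\bigoplus_jA_1^{\otimes j}
\]
is a Hopf algebra under the shuffle product and deconcatenation.

In weights $<p$, the indecomposables of $\cH(A)$ form a Lie coalgebra $\cL(A)$. It is the largest Lie subcoalgebra of the cofree Lie coalgebra $\coLie(A_1)$ whose weight $2$ part lies in the kernel of $\Lambda^2A_1\to A_2$. The cobracket $\delta$ is injective on $\coLie_j(A_1)$ for $2\le j<p$. The \emph{letters} of $\xi\in\coLie_j(A_1)$ are the elements of the smallest subspace $W\subseteq A_1$ with $\xi\in\coLie_j(W)$. For $A=k_*(F)$ we write $T_{i,j}(F)$, $\cH(F)$ and $\cL(F)$.

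The \emph{Arnold algebra} $\mathrm{Ar}(S)$ of a finite set $S$ is the exterior algebra on symbols $\omega_{ab}=\omega_{ba}$, for $a\ne b$ in $S$, modulo the relations $\omega_{ab}\omega_{bc}+\omega_{bc}\omega_{ca}+\omega_{ca}\omega_{ab}=0$. If $S\subset F$, the Steinberg relation gives a homomorphism $\mathrm{Ar}(S)\to k_*(F)$, $\omega_{ab}\mapsto[a-b]$.

\begin{defn}\label{def:poly}
The field $F$ is \emph{polylogarithmic in weight $j$} if $\cH_j(F)$ is the union of the images of $\cH_j(\mathrm{Ar}(S))$, as $S$ runs over the finite subsets of $F$.
\end{defn}

A discrete valuation on a field $E$ with residue field $\kappa$, together with a uniformiser, defines a \emph{specialisation} homomorphism of algebras $k_*(E)\to k_*(\kappa)$. It reduces units and kills the uniformiser \cite{Mil}. It induces maps on $T_{i,j}$ and $\cL$.

\subsection{Differential graded algebras}
By a \emph{dg algebra} we mean a commutative differential graded algebra $B=\bigoplus_{j\ge0}B_j$ with an extra weight grading and $B_0=k$, truncated to weights $<p$. Only symmetric groups of order prime to $p$ act on its products. So the homotopy theory is as in characteristic $0$: dg algebras are equivalent to $E_\infty$-algebras, and they have minimal models.

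We write $Q(B)$ for the derived indecomposables, that is, the generators of a minimal model. A map $C\to B$ gives an exact triangle
\begin{equation}\label{eq:JZ}
Q(C)\to Q(B)\to Q(k\otimes^L_CB).
\end{equation}
If the map is a quasi-isomorphism in weights $<j$, then $B$ is obtained from $C$ by adding generators of weight $\geq j$. Hence
\begin{equation}\label{eq:cone}
\mathrm{cone}(C_j\to B_j)\xrightarrow{\ \sim\ }\mathrm{cone}\bigl(Q(C)_j\to Q(B)_j\bigr).
\end{equation}

We view a graded algebra $A$ as a dg algebra with $A_j$ in cohomological degree $j$. Then $Q(A)$ lies in degrees $\geq1$, with $H^1Q(A)=\cL(A)$. The degree $1$ generators of the minimal model generate the Chevalley--Eilenberg complex $\CE(\cL(A))$. The algebra $\Tor^A(k,k)$ is free graded-commutative on $Q(A)[1]$. Therefore $A$ is Koszul in weights $\le n$ if and only if $Q(A)$ lies in degree $1$ in those weights.

The main object of Sections \ref{sec:rank} and \ref{sec:low} is
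\[
\bar A=k_*(F)\otimes^L_{\Lambda(F)}k,\qquad H^r(\bar A)_j=\Tor^{\Lambda(F)}_{j-r,\,j}(k_*(F),k).
\]
Its minimal model is that of $k_*(F)$ with the generators of weight $1$ set to zero. So $\bar A_1\simeq0$, and $Q(\bar A)_j=Q(k_*(F))_j$ for $j\ge2$.

\section{Polylogarithms}\label{sec:poly}
In this section all weights are less than $p$.

\subsection{Correlators}
Cyclic words $(x_0,\dots,x_j)$ in elements of $F$, with $j\ge1$, span a Lie coalgebra \cite{Gon19}, with cobracket
\begin{equation}\label{eq:cobracket}
\delta(x_0,\dots,x_j)=\sum_{a=0}^{j}\sum_{b=1}^{j-1}(x_a,x_{a+1},\dots,x_{a+b})\wedge(x_a,x_{a+b+1},\dots,x_{a+j}).
\end{equation}
Indices are taken modulo $j+1$. Each term cuts the circle along a chord from an entry $x_a$, which is duplicated, to a gap between two other entries.

The assignment $(x_0,x_1)\mapsto[x_0-x_1]$ extends uniquely to a map of Lie coalgebras into $\coLie(k_1(F))$. The image of a word is the \emph{correlator} $\Cor(x_0,\dots,x_j)$. In weight $2$, the cobracket \eqref{eq:cobracket} is zero or an Arnold relation. So the correlator comes from $\cL_j(\mathrm{Ar}(\{x_0,\dots,x_j\}))$, and in particular it lies in $\cL_j(F)$. We write $\cP(F)\subseteq\cL(F)$ for the span of the correlators.

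Correlators are invariant under translations of $F$, and they vanish when all entries are equal. In weights $\geq2$ they are also invariant under dilations, and $\Cor(x,0,\dots,0)=0$. These facts follow from \eqref{eq:cobracket} by induction on the weight. They and the next lemma are as in \cite[Section 2]{CMRR}.

\begin{lem}\label{lem:special}
Let $x_0,\dots,x_j$ be integral for a discrete valuation, with residues $\bar x_a$ not all equal. Then $\Cor(x_0,\dots,x_j)$ specialises to $\Cor(\bar x_0,\dots,\bar x_j)$.
\end{lem}
\begin{proof}
This is clear for $j=1$. For $j\ge2$ we compare cobrackets, by induction. The only terms of \eqref{eq:cobracket} in question have a factor whose entries all have the same residue. Such a factor occurs in two terms, with opposite signs, in which its first or its last entry is duplicated. The two complementary factors have the same specialisation. So these terms cancel, and the corresponding terms of $\delta\Cor(\bar x_0,\dots,\bar x_j)$ are zero.
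\end{proof}

\begin{lem}\label{lem:line}
Let $j\geq2$, and let $\xi\in\cL_j(F(t))$ have its letters in the span of $k_1(F)$ and the classes $[t-a]$, $a\in F$. Then the specialisations of $\xi$ at any two points of $F$ differ by an element of $\cP_j(F)$.
\end{lem}
\begin{proof}
We have $\xi\in\cL_j(A')$, where $A'\subseteq k_*(F(t))$ is the subalgebra generated by the given classes. By \cite{Mil}, $A'$ is a free $k_*(F)$-module on $1$ and the $[t-a]$. So $k\otimes^L_{k_*(F)}A'=k\oplus W$, where $W$ has basis $\{[t-a]\}$ and $W^2=0$. Now \eqref{eq:JZ} gives an exact sequence
\[
\cL_j(F)\to\cL_j(A')\to\coLie_j(W).
\]
By \eqref{eq:cobracket}, the second map sends $\Cor(t,a_1,\dots,a_j)$ to the word $[t-a_1]\cdots[t-a_j]$. Hence $\xi$ is a constant plus a combination of such correlators. We conclude by Lemma \ref{lem:special}.
\end{proof}

\subsection{The filtration by consecutive zeros}
Let $\bar\cP=\cP(F)/\cP_1(F)$. This is a Lie coalgebra in weights $\geq2$. For $e\geq1$, let $\Fil^e\subseteq\bar\cP$ be spanned by the correlators with at least $e$ cyclically consecutive entries equal to $0$. Translation invariance gives
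\begin{equation}\label{eq:Fil1}
\Fil^1=\bar\cP.
\end{equation}
Let $\cG_{d,e}$ be the part of $\Fil^e/\Fil^{e+1}$ of weight $d+e$.

Consider words $w=[u_1,n_1|\cdots|u_r,n_r]$ with $u_i\in F^\times$ and $n_i\geq1$. The \emph{length} of $w$ is $|w|=\sum n_i$. Put $x_0=1$ and $x_i=u_1\cdots u_i$, and write $0^e$ for a string of $e$ zeros. Define
\begin{equation}\label{eq:S}
S_e(w)=(-1)^{r+1}\Cor(0^e,x_0,0^{n_1-1},x_1,\dots,0^{n_r-1},x_r)\in\cG_{|w|,e}.
\end{equation}
These elements span $\cG_{d,e}$ for $d\geq1$, and $\cG_{d,e}=0$ for $d\le0$.

\begin{lem}\label{lem:deconc}
We have $\delta\Fil^e\subseteq\sum_{a+b\geq e}\Fil^a\wedge\Fil^b$. In the associated graded Lie coalgebra $\cG$,
\[
\delta S_e(w)=\sum_{w=w'w''}\ \sum_{a+b=e}S_a(w')\wedge S_b(w''),
\]
where $w',w''$ are nonempty and $a,b\geq1$.
\end{lem}
\begin{proof}
We sort the cuts of \eqref{eq:S} by their position relative to the block $0^e$. A gap is \emph{inner} if it lies between two zeros of this block.
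\begin{enumerate}
\item The entry is outside the block and the gap is not inner. One factor contains the whole block, and the other is in $\Fil^1$ by \eqref{eq:Fil1}. The total filtration is at least $e+1$.
\item The entry is in the block. Either one factor consists of zeros, or the two factors contain blocks of total length $e+1$.
\item The entry is a zero outside the block and the gap is inner. This zero lengthens the piece of the block in each factor, so the total filtration exceeds $e$.
\item The entry is $x_i$ and the gap is inner. For $i=0$ or $r$, one factor is $\Cor(x_i,0,\dots,0)$, which is zero in $\bar\cP$. For $0<i<r$ we obtain the stated terms, using invariance under dilations.\qedhere
\end{enumerate}
\end{proof}

The words $w$ span a Hopf algebra under deconcatenation and the quasi-shuffle product $*$, in which $[u,m]$ and $[u',m']$ merge to $[uu',m+m']$. Let $\cC=\bigoplus_d\cC_d$ be its Lie coalgebra of indecomposables, graded by length. Hoffman's isomorphism with the shuffle algebra \cite{Hof} has denominators dividing $d!$ in length $d$. So $\cC$ is cofree in lengths $<p$.

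\begin{defn}
Let $\mathrm{Sc}(F)\subseteq\F_p^\times$ be the subgroup generated by the following integers: the characteristic of $F$, if it is positive; and every $N\ge1$ which is invertible in $F$ and in $\F_p$, and such that $X^N-a$ splits over $F$ for all $a\in F$.
\end{defn}

Part (1) of the next lemma is a quasi-shuffle relation of the kind used by D.~Rudenko in \cite{Rud23}. Distribution relations were used to separate weights in \cite{CGRR} and \cite{CRR}. In positive characteristic, the Frobenius endomorphism does this without any extraction of roots.

\begin{lem}\label{lem:scaling}\
\begin{enumerate}
\item $S_e$ induces a surjection $\cC_d\to\cG_{d,e}$.
\item For each $\lambda\in\mathrm{Sc}(F)$ there is an endomorphism $\Psi$ of the graded Lie coalgebra $\cC$ such that $S_e\circ\Psi=\lambda^eS_e$ for all $e$.
\end{enumerate}
\end{lem}
\begin{proof}
First let the $u_i$ be independent variables over $\Q$, and consider
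\[
L(w;h)=\sum_{0<m_1<\dots<m_r}\ \prod_{i=1}^r\frac{u_i^{m_i}}{(m_i+h)^{n_i}}.
\]
Define $\Psi_N$ on words, letter by letter, by $\Psi_N[u,m]=N^{m-1}\sum_{v^N=u}[v,m]$. Directly from the series,
\begin{equation}\label{eq:series}
L(w*w';h)=L(w;h)L(w';h),\qquad L(\Psi_Nw;h)=L(w;h/N).
\end{equation}
By the integral representation of multiple polylogarithms and the shuffle relations, the coefficient of $h^e$ in $L(w;h)$ is, modulo products, the iterated integral
\[
(-1)^r\,I(0;0^e,x_0,0^{n_1-1},\dots,x_{r-1},0^{n_r-1};x_r).
\]
Modulo products, the symbol of $I(a_0;a_1,\dots,a_j;a_{j+1})$ is $\Cor(a_1,\dots,a_{j+1})-\Cor(a_0,\dots,a_j)$; see \cite{CMRR}. So the symbol of this coefficient is the negative of \eqref{eq:S}, plus or minus a correlator with $e+1$ consecutive zeros.

Thus \eqref{eq:series} gives linear relations among correlators, with $p$-integral coefficients when $p\nmid N$. Their letters are monomials and binomials in the variables. These generate a group whose only constants are roots of unity of order prime to $p$. Hence the relations hold modulo $p$.

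Every correlator in them has one entry $0$ and one entry $1$. By Lemma \ref{lem:special} we may therefore reduce to the characteristic of $F$ and then specialise the variables, one at a time, to arbitrary elements of $F^\times$. We obtain $S_e(w*w')=0$ in $\cG$, which proves (1). We also obtain $S_e\Psi_N=N^{-e}S_e$, for $N$ as in the definition of $\mathrm{Sc}(F)$.

If $F$ has characteristic $\ell>0$, put $\Psi[u,m]=\ell^{-m}[u^\ell,m]$. Since $[x^\ell-y^\ell]=\ell[x-y]$, raising all entries to the $\ell$\textsuperscript{th} power multiplies a correlator of weight $j$ by $\ell^j$. So $S_e\Psi=\ell^eS_e$.

All these operators respect the merging of letters, so they act on $\cC$. Composing them gives (2), because $\F_p^\times$ is finite.
\end{proof}

\subsection{Cofreeness}
\begin{prop}\label{prop:cofree}
Suppose that $|\mathrm{Sc}(F)|\geq n^2$. Then $H^r(\CE(\bar\cP))=0$ for $r\geq2$, in weights $\le n$.
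\end{prop}
\begin{proof}
The filtration is finite in each weight, so it suffices to prove this for $\cG$. We dualise, and work with linearly compact vector spaces and completed tensor products, in lengths $d<n$. Then $\mathfrak f=\cC^\vee$ is a free Lie algebra. By Lemma \ref{lem:scaling}(1), for $d+e\le n$ the space $\mathfrak n_{d,e}=\cG_{d,e}^\vee$ is a closed subspace of $\mathfrak f_d$.

Let $\mathfrak m\subseteq\mathfrak f$ be the closed Lie subalgebra generated by these subspaces. Let $\mathfrak m_{d,e}$ be the closed span of the iterated brackets of total bidegree $(d,e)$. Only values $1\le e<n^2$ occur. Choose a generator $\lambda$ of $\mathrm{Sc}(F)$, and let $\Psi$ be as in Lemma \ref{lem:scaling}(2). Then $\Psi^\vee$ acts on $\mathfrak m_{d,e}$ by $\lambda^e$, and these scalars are distinct. So $\mathfrak m=\bigoplus\mathfrak m_{d,e}$ is bigraded. By Lemma \ref{lem:deconc}, it coincides with the Lie algebra $\cG^\vee$ in bidegrees with $d+e\le n$.

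It remains to apply the Shirshov--Witt theorem, whose homological proof works here. By the Poincar\'e--Birkhoff--Witt theorem, the tensor algebra $U\mathfrak f$ is a free $U\mathfrak m$-module. Hence $k$ has a free resolution of length $1$ over $U\mathfrak m$, and $H_r(\mathfrak m)=0$ for $r\geq2$. The part of $H_r(\mathfrak m)$ with $d+e\le n$ is dual to the corresponding part of $H^r(\CE(\cG))$.
\end{proof}

\section{The rank filtration}\label{sec:rank}
In this section $F$ is infinite, $j\geq2$, and $m=2j+1\le p-2$. Our aim is the following.

\begin{prop}\label{prop:rank}
The natural map $H^r(\bar A)_j\to H^rQ(\bar A)_j$ is zero for $r\geq2$. For $r=1$, its image is contained in $\cP_j(F)\subseteq\cL_j(F)$.
\end{prop}

The idea is that, in a range, $\bar A$ is the mod-$p$ $K$-theory of $F$ modulo tensoring with lines. The Chern character of a bundle of rank $<j$ is decomposable in weight $j$, while ranks $\geq j$ contribute only in homological degrees $\geq2j-1$.

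We use the homological grading in which a class of weight $a$ and cohomological degree $r$ has degree $2a-r$. Homology of spaces and spectra has coefficients in $k$.

\subsection{Steinberg modules}
The spectrum of an $E_\infty$-monoid graded by rank has a functorial filtration $F_r$ by total rank. The homology of $F_r/F_{r-1}$ is that of the rank $r$ part of the $E_\infty$-indecomposables of its chain algebra. For $\cV(F)=\coprod_rB\GL_r(F)$, the spectrum is $K(F)$ and this is a version of the rank filtration of J.~Rognes \cite{Rog}.

Let $\mathrm{St}(V)$ be the Steinberg module of a vector space $V$, placed in degree $\dim V$. Concatenation of apartments makes $\mathrm{St}$ a commutative algebra for the tensor product $(M\otimes M')(V)=\bigoplus_{V=W\oplus W'}M(W)\otimes M'(W')$. Since $F$ is infinite, a parabolic subgroup of $\GL_r(F)$ has the homology of its Levi subgroup \cite{NS}. So the bar construction on the chains of $\cV(F)$ is given by the homotopy orbits of $\mathrm{St}$. It follows (see \cite[Section 6]{GKRW}) that
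\begin{equation}\label{eq:layers}
k\otimes(F_r/F_{r-1})\simeq Q(\mathrm{St})(F^r)_{h\GL_r(F)}[-1],
\end{equation}
naturally in $F$. Here $Q$ denotes $E_\infty$-indecomposables, in all ranks.

A \emph{frame} of $V$ is an unordered decomposition $\varphi$ of $V$ into lines. Let $\coLie(\varphi)$ be the span of the orderings of its lines, modulo shuffles. The next lemma combines results of \cite{GKRW}, \cite{MPW} and \cite{CRR}. We include a proof valid over $k$.

\begin{lem}\label{lem:X}
Let $\dim V=r\ge1$. The homology of $Q(\mathrm{St})(V)$ is a single module $X(V)$, in degree $2r-1$. There is a natural map $X(V)\to\bigoplus_\varphi\coLie(\varphi)$. For any nonzero $h\in V^*$, it induces an isomorphism onto the sum over the frames with no line in $\ker h$.
\end{lem}
\begin{proof}
The quotient of $\mathrm{St}$ by its part of rank $\geq2$ is a square-zero algebra on the lines. Its indecomposables at $V$ are $\bigoplus_\varphi\coLie(\varphi)$, in degree $2r-1$. This holds in any characteristic, because $\Sigma_r$ acts freely on ordered frames. The quotient map gives the natural map.

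Now restrict everything to subspaces of $V$, and let $\mathrm{St}_h$ be the subalgebra supported on the subspaces of $\ker h$. For $W\not\subseteq\ker h$, the Solomon--Tits basis gives
\[
\mathrm{St}(W)=\bigoplus_{L\subseteq W,\ L\not\subseteq\ker h}\mathrm{St}(W\cap\ker h)\cdot\mathrm{St}(L),
\]
where $L$ runs over lines. So $\mathrm{St}$ is free over $\mathrm{St}_h$, and $k\otimes^L_{\mathrm{St}_h}\mathrm{St}$ is the square-zero algebra on the lines outside $\ker h$. Since $Q(\mathrm{St}_h)(V)=0$, the lemma follows from the triangle \eqref{eq:JZ}.
\end{proof}

Take $V=F^j$ and $X=X(V)$. The stabiliser of $h$ in $\GL(V)$ acts simply transitively on the ordered bases $(v_i)$ with all $h(v_i)=1$. By Lemma \ref{lem:X}, the restriction of $X$ to this stabiliser is induced from the $\Sigma_j$-module $\coLie(\varphi)$. That module has no homology, since $2\le j<p$. Let $Z$ be the kernel of the augmentation $k[V^*\setminus0]\to k$. Shapiro's lemma gives
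\[
H_0(\GL(V),X)=0,\qquad H_1(\GL(V),X)=(X\otimes Z)_{\GL(V)}.
\]
Together with \eqref{eq:layers}, this proves the following.

\begin{lem}\label{lem:conn}
The homology of $K(F)/F_{j-1}$ vanishes in degrees $<2j-1$. In degree $2j-1$ it is naturally a quotient of $(X\otimes Z)_{\GL(V)}$.\qed
\end{lem}

\subsection{The Chern character}
For a smooth scheme or classifying stack $Y$ over $F$, let
\[
C(Y)=\bigoplus_{a\le m}R\Gamma(Y,k(a))[2a]
\]
be its algebra of mod-$p$ motivic cochains, truncated to weights $\le m$. We use three standard facts.
\begin{enumerate}
\item[(C1)] $\pi_*C(F)=k_*(F)[\tau]$ in weights $\le m$, where $\tau$ has weight $1$ and degree $2$. This is the Beilinson--Lichtenbaum form of the Rost--Voevodsky theorem \cite{SV,Voe}.
\item[(C2)] If $Y$ is a finite product of stacks $B\GL_r$, then $C(Y)$ is the free $C(F)$-algebra on the Chern classes.
\item[(C3)] There is a natural map of $E_\infty$-rings $\mathrm{ch}\colon K(Y)\to C(Y)$, whose components of weight $0$ and $1$ are the rank and $c_1$. It induces isomorphisms $H_d(K(F))\cong\pi_dC(F)$ for $d\le m$.
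\end{enumerate}
We recall the origin of (C3). The motivic filtration on $K$-theory is multiplicative, with graded pieces $\mathbb Z(a)[2a]$; see \cite{Lev,GRSO}. For a primitive root $q$ modulo $p$, the Adams operation $\psi^q$ is a $p$-local $E_\infty$-map \cite{BH} acting by $q^a$ on the $a$\textsuperscript{th} piece. These scalars are distinct modulo $p$ for $a\le m$, so they split the truncated filtered ring. For a field, the discarded step of the filtration is $(m+1)$-connective. Finally, the mod-$p$ homotopy and homology of a connective spectrum agree in degrees $<2p-3$.

By (C1), the algebra $C(F)/\tau$ has its weight $a$ homotopy in degree $a$ only, so it is $k_*(F)$. Thus $\bar A$ is the $C(F)$-algebra obtained by freely killing the weight $1$ part of $C(F)$. Let $H=BF^\times$ be the rank $1$ part of $\cV(F)$. It acts on $K(F)$ by tensor product, preserving the rank filtration.

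\begin{lem}\label{lem:orbits}
Every map of $C(F)$-algebras $C(F)\otimes^L_{k[H]}k\to\bar A$, where $k[H]$ acts through $\mathrm{ch}$, is an isomorphism on $\pi_d$ for $d<2j$.
\end{lem}
\begin{proof}
In degrees $<p$, the algebra $k[H]$ is free on $F^\times/p$ in degree $1$ and $\mu_p$ in degree $2$. Under $\mathrm{ch}$ these generators go to a basis of $\pi_*C(F)_1$, plus terms of higher weight. So the source is obtained from $C(F)$ by adding cells, which we place in weight $1$, and the map respects the decreasing filtrations by weight. On associated graded algebras we get a weight-preserving $C(F)$-algebra endomorphism of $\bar A$. Such an endomorphism is unique up to homotopy, since $\bar A_1\simeq0$. Hence it is an equivalence.
\end{proof}

\begin{lem}\label{lem:factor}
For $d<2j$, the map $\pi_d\bar A_j\to\pi_dQ(\bar A)_j$ factors through $H_d\bigl((K(F)/F_{j-1})_{hH}\bigr)$, naturally in $F$.
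\end{lem}
\begin{proof}
Let $B$ be a weight-graded $C(F)$-algebra with $B_0=k$. For $Y$ as in (C2), let $Y^B$ be the space of weight-preserving $C(F)$-algebra maps $C(Y)\to B$. By (C2), the functor $Y\mapsto Y^B$ preserves finite products, and
\begin{equation}\label{eq:points}
(B\GL_r)^B\simeq\prod_{1\le a\le\min(r,m)}\Omega^\infty B_a.
\end{equation}
So direct sum and tensor product make $\cV^B=\coprod_r(B\GL_r)^B$ an $E_\infty$-semiring. Evaluation at $F$-points gives a rank-preserving semiring map $\cV(F)\to\cV^B$.

The Chern character is a morphism of presheaves of $E_\infty$-semirings $\coprod_rB\GL_r\to\Omega^\infty C(-)$. In other words, it is a coherent system of elements of the rings $C(Y)$. Applying the tautological ring maps $C(Y)\to\mathrm{Map}(Y^B,B)$, we obtain a semiring map $\cV^B\to\Omega^\infty B$. It is natural in $B$, and it extends $\mathrm{ch}$ on $\cV(F)$. Let $K^B$ be the spectrum of $\cV^B$. We thus have ring maps $K(F)\to K^B\to B$.

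Apply this to $\bar A$ and to its map to the square-zero algebra $B'=k\oplus Q(\bar A)_j$. In both cases the rank $1$ part of $\cV^B$ is contractible, by \eqref{eq:points}. So the maps from $K(F)$ pass to the homotopy orbits under $H$, and we get a commutative diagram
\[
\begin{array}{ccccc}
K(F)_{hH}&\longrightarrow&K^{\bar A}&\longrightarrow&\bar A\\
&&\downarrow&&\downarrow\\
&&K^{B'}&\longrightarrow&B'.
\end{array}
\]
By (C3) and Lemma \ref{lem:orbits}, the top row induces an isomorphism $H_d(K(F)_{hH})\cong\pi_d\bar A$ for $d<2j$.

By \eqref{eq:points}, $\cV^{B'}$ agrees with the monoid $\mathbb N$ in ranks $<j$. Since $j<p$, the unit map from the sphere spectrum to $F_{j-1}K^{B'}$ is a homology equivalence. Hence $K^{B'}\to B'/k=Q(\bar A)_j$ factors canonically through $K^{B'}/F_{j-1}$. The map $K(F)_{hH}\to K^{B'}$ preserves the rank filtration, and the lemma follows.
\end{proof}

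\subsection{Proof of Proposition \ref{prop:rank}}
The case $r\geq2$ follows from Lemmas \ref{lem:conn} and \ref{lem:factor}. For $r=1$, note that $H$ is connected, so that taking orbits does not change the lowest homology group. The image in question is therefore contained in the image of a map
\[
\varepsilon\colon(X\otimes Z)_{\GL_j(F)}\to\cL_j(F),
\]
which is natural for extensions of $F$. We show that $\varepsilon$ takes values in $\cP_j(F)$. Over $\Q$, the source of $\varepsilon$ is the Goncharov Lie coalgebra of A.~Kupers, D.~Rudenko and I.~Sierra \cite{KRS}, and \eqref{eq:decomp} below is their decomposition relation.

Let $h_0$ be the covector $(1,\dots,1)$. Let $\xi_0\in X(F^j)$ correspond to the ordered standard frame under Lemma \ref{lem:X} for $h_0$. For a covector $z=(z_1,\dots,z_j)$ of independent variables, put
\[
c(z)=\varepsilon\bigl(\xi_0\otimes((z)-(h_0))\bigr)\in\cL_j(F(z)).
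\]
Let $E\supseteq F$, $\xi\in X(E^j)$ and $0\neq h\in(E^j)^*$, and let $y$ be a covector of independent variables over $E$. By Lemma \ref{lem:X}, we can write $\xi=\sum_v\alpha_v\,g_v\xi_0$. Here $v$ runs over ordered bases with $h(v_i)=1$, and $g_v$ sends the standard basis to $v$. Therefore
\begin{equation}\label{eq:expand}
\varepsilon\bigl(\xi\otimes((y)-(h))\bigr)=\sum_v\alpha_v\,c\bigl(y(v_1),\dots,y(v_j)\bigr).
\end{equation}
Take $E=F(z)$, $\xi=\xi_0$ and $h=z$. The frames occurring in $\xi_0$ are defined over $F$, so we get
\begin{equation}\label{eq:decomp}
c(z)=c(y)-\sum_v\alpha_v\,c\left(\frac{y(v_1)}{z(v_1)},\dots,\frac{y(v_j)}{z(v_j)}\right),
\end{equation}
where $v$ now runs over finitely many bases of $F^j$.

Let $Y\subset\mathbb A^j_F$ be the complement of the hyperplanes $z(v_i)=0$ and their images under $\Sigma_j$. Along any prime divisor of $Y$, the arguments of each term on the right of \eqref{eq:decomp} have residues which are algebraically independent over $F$. So the valuation of that divisor kills all letters on the right. It follows that the letters of $c(z)$ are classes of units on $Y$.

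We may therefore evaluate $c$ at points of $Y(F)$, and restrict it to lines, by iterated specialisation. The units of $Y$ are products of linear forms and their inverses. By Lemma \ref{lem:line}, the class of $c(a)$ modulo $\cP_j(F)$ is independent of $a\in Y(F)$. The shuffle relations give $\sum_{\sigma\in\Sigma_j}\sigma\xi_0=0$, so $\sum_\sigma c(\sigma a)=0$. Since $j<p$, we conclude that $c(a)\in\cP_j(F)$.

Finally, $X\otimes Z$ is spanned by the elements $\xi\otimes((h')-(h))$. Over $F(y)$, the image of such an element is a difference of two expressions \eqref{eq:expand} with $E=F$. Specialise $y$ to a sufficiently general $F$-point. The image becomes a combination of values $c(a)$ with $a\in Y(F)$, so it lies in $\cP_j(F)$.\qed

\section{Koszulity in low weights}\label{sec:low}
\begin{thm}\label{thm:low}
Let $F$ be infinite, let $n\geq3$, and suppose that $|\mathrm{Sc}(F)|\geq n^2$. Then, in all weights $j\le n$, the field $F$ is polylogarithmic and \eqref{eq:K} and \eqref{eq:MK} hold.
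\end{thm}
\begin{proof}
We have $p>n^2\geq2n+3$, so Proposition \ref{prop:rank} applies for $2\le j\le n$. The inclusion $\cP(F)\subseteq\cL(F)$ gives a map of dg algebras $C=\CE(\bar\cP)\to\bar A$. We show by induction that it is a quasi-isomorphism in each weight $j\le n$. This is clear for $j\le1$.

Assume it in weights $<j$, and let $D$ be the cone in weight $j$. By \eqref{eq:cone}, $D$ is also the cone of $\cP_j(F)[-1]\to Q(\bar A)_j$. So
\[
H^rD=0\quad(r\le0),\qquad H^1D=\cL_j(F)/\cP_j(F),\qquad H^rD=H^rQ(\bar A)_j\quad(r\geq2).
\]
For $r\geq1$, the map $H^r(\bar A)_j\to H^rD$ is zero by Proposition \ref{prop:rank}. It is also surjective, because $H^{r+1}(C)_j=0$ by Proposition \ref{prop:cofree}. Hence $D$ is acyclic, which completes the induction.

In weights $\le n$, it follows that $Q(k_*(F))$ lies in degree $1$, which is \eqref{eq:K}. It also follows that $H^r(\bar A)=0$ for $r\geq2$, which is \eqref{eq:MK}. Lastly, the union of the images of the $\cH(\mathrm{Ar}(S))$ is a subalgebra of $\cH(F)$. It surjects onto the indecomposables $\cL_j(F)=\cP_j(F)$ for $j\le n$, so it is all of $\cH(F)$ in those weights.
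\end{proof}

\begin{proof}[Proof of Theorem B]
The field $F$ is infinite, and every separable polynomial of degree $<p$ splits over it. So every prime less than $p$ lies in $\mathrm{Sc}(F)$, and $|\mathrm{Sc}(F)|=p-1$. The claim is trivial in weights $\le2$, and otherwise it follows from Theorem \ref{thm:low}.
\end{proof}

\section{Koszulity in low homological degrees}
In the next two subsections we prove Theorem C by induction on the weight $j$. We prove it simultaneously for all fields containing the given one, and for the algebras $L_d$ defined below. Put $s=\min(n,j-1)$. We must show that $T_{i,j}=0$ for $i\le s$. In lower weights, we may assume that $T_{i,*}$ is diagonal for all $i\le n$.

\subsection{Rational function fields}\label{ssec:milnor}
Let $L_d\subseteq k_*(F(t))$ be the subalgebra generated by the nonzero polynomials of degree $\le d$. By Milnor's theorem and its proof \cite{Mil}, $L_0=k_*(F)$, and for $d\geq1$ the residue maps give an isomorphism of $L_{d-1}$-modules
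\begin{equation}\label{eq:milnor}
L_d/L_{d-1}\cong\bigoplus_{f}k_{*-1}(F[t]/f).
\end{equation}
Here $f$ runs over the monic irreducible polynomials of degree $d$, and $L_{d-1}$ acts through reduction modulo $f$. We extend Milnor's argument to higher syzygies. An extension by one step, for the polylogarithmic complex, is due to Rudenko \cite{Rud21}.

\begin{lem}\label{lem:large}
Let $A=L_{d-1}$ and $B=k_*(F[t]/f)$. For $r\le n-1$, the part of $\Tor^A_r(k,B)$ of weight $<j$ is concentrated in weight $r$.
\end{lem}
\begin{proof}
A finite subset $S$ of $F[t]/f$ lifts to a set of polynomials of degree $<d$. Their differences are nonzero polynomials of degree $<d$. So $\mathrm{Ar}(S)\to B$ factors through $A$. By hypothesis, $\cH_a(A)\to\cH_a(B)$ is therefore surjective for $a\le n$.

We now argue as for large homomorphisms \cite{Levin}. Since $A\to B$ is surjective, there is a multiplicative spectral sequence
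\begin{equation}\label{eq:ss}
E^2_{a,b}=\Tor^B_a(k,k)\otimes\Tor^A_b(k,B)\ \Longrightarrow\ \Tor^A_{a+b}(k,k).
\end{equation}
Work in weights $<j$, and let $r\le n-1$ be minimal such that $E^2_{0,r}$ has a nonzero class off the diagonal. This class cannot survive, by the induction hypothesis for $A$. So it is hit from some $E_{a,b}$ with $a+b=r+1$ and $b<r$.

By the induction hypothesis for $B$, that term is $\cH_a(B)\otimes\Tor^A_b(k,B)$. The first factor consists of permanent cycles, because it comes from $\cH_a(A)$. So does the second, because it lies on the vertical edge. Hence all differentials from this term vanish, a contradiction.
\end{proof}

\begin{prop}\label{prop:homotopy}
For $i\le s$, the maps $T_{i,j}(L_{d-1})\to T_{i,j}(L_d)$ are surjective, and $T_{i,j}(F)\to T_{i,j}(F(t))$ is an isomorphism.
\end{prop}
\begin{proof}
Let $M$ be the fibre of the map of $L_d$-modules $k\otimes^L_{L_{d-1}}L_d\to k$. Then $H_b(M)=\Tor_b^{L_{d-1}}(k,L_d/L_{d-1})$, and there is an exact sequence
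\[
T_{i,j}(L_{d-1})\to T_{i,j}(L_d)\to H_{i-1}(M\otimes^L_{L_d}k)_j.
\]
The last group is filtered by subquotients of the weight $j$ parts of $H_b(M)\otimes\Tor^{L_d}_a(k,k)$, with $a+b=i-1$. By \eqref{eq:milnor} and Lemma \ref{lem:large}, the first factor contributes only in weight $b+1$. The second then has weight $<j$, so it contributes only in weight $a$. The total weight is $i<j$, so the last group is zero.

Taking the union over $d$, we see that $T_{i,j}(F)\to T_{i,j}(F(t))$ is surjective. Specialisation provides a left inverse.
\end{proof}

Once $T_{i,j}(F)=0$ is proved, Proposition \ref{prop:homotopy} also gives the induction step for the $L_d$. We record one more consequence. Let $\kappa/F$ be a finitely generated purely transcendental extension, and let $\Lambda(W)$ be an exterior algebra on generators of weight $1$. By the K\"unneth formula and the induction hypothesis,
\begin{equation}\label{eq:stalk}
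T_{i,j}(F)\xrightarrow{\ \sim\ }T_{i,j}\bigl(k_*(\kappa)\otimes\Lambda(W)\bigr)\qquad\text{for } i\le s.
\end{equation}

\subsection{Contraction along a simplex}\label{ssec:simplex}
We deduce from \eqref{eq:stalk} that $T_{i,j}(F)=0$. We use semilocal simplices, as in \cite{SV} and \cite{Sus}. To pass from fields to these rings, we use the simplex of monomial valuations familiar from Berkovich geometry.

Fix $N\geq j$. For a nonempty subset $\sigma\subseteq\{0,\dots,N\}$, let $\mathbb P_\sigma\subseteq\mathbb P^N_F$ be the coordinate subspace with coordinates $t_a$, $a\in\sigma$. Let $O_\sigma$ be its semilocal ring at the coordinate points. This is the ring of the algebraic simplex of dimension $|\sigma|-1$, localised at its vertices. These localised simplices form a cosimplicial scheme $\hat\Delta^\bullet$.

For a diagram $D$ of complexes, with restriction maps $D(\sigma)\to D(\sigma')$ for $\sigma'\subset\sigma$, put
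\[
\Tot D=\bigoplus_\sigma D(\sigma)[\,|\sigma|-1\,],
\]
with the alternating sum of the restriction maps added to the differential. If $D$ is constant, then $\Tot D\simeq D$. If $D(\sigma)=M_{|\sigma|-1}$ for a simplicial vector space $M$, then $\Tot D$ is quasi-isomorphic to the normalised complex of $M$ cut off above degree $N$. In particular $H_q(\Tot D)=\pi_qM$ for $q<N$.

\begin{lem}\label{lem:acyclic}
We have $H_i\bigl(\Tot\BAR_j(k_*(O_\sigma))\bigr)=0$ for $i<j$.
\end{lem}
\begin{proof}
By M.~Kerz \cite{Ker} and the Rost--Voevodsky theorem, $k_a(O_\sigma)=H^a_{\mathrm{et}}(O_\sigma,\mu_p^{\otimes a})$. By the Beilinson--Lichtenbaum theorem, this group is a shift of the cone of
\[
\tau\colon R\Gamma(O_\sigma,k(a-1))\to R\Gamma(O_\sigma,k(a)).
\]
For $a\geq1$, the total complex of $R\Gamma(\hat\Delta^\bullet,k(a))$ is acyclic. This is the rational contractibility theorem of Suslin and Voevodsky \cite{SV,Sus}. Hence $\pi_*k_a(\hat\Delta^\bullet)=0$ for $a\geq2$.

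In degree $i<j$, the complex $\BAR_j$ is a sum of terms $k_{a_1}\otimes\dots\otimes k_{a_i}$ with some $a_\nu\geq2$. By the Eilenberg--Zilber theorem, each term is acyclic on $\hat\Delta^\bullet$. The claim follows, since $N\geq j$.
\end{proof}

\begin{lem}\label{lem:inject}
For $i\le s$, the map $T_{i,j}(F)\to H_i\bigl(\Tot\BAR_j(k_*(O_\sigma))\bigr)$ is injective.
\end{lem}
\begin{proof}
Let $\Sigma_\sigma=\{\rho\in\mathbb R_{\geq0}^\sigma:\sum\rho_a=1\}$. For a homogeneous polynomial, set
\[
\Bigl|\sum c_\alpha t^\alpha\Bigr|_\rho=\max_{c_\alpha\neq0}\rho^\alpha.
\]
Let $\sigma(\rho)$ be the support of $\rho$, and let $E_\rho$ be the function field of $\mathbb P_{\sigma(\rho)}$. The formula defines a nonarchimedean absolute value on $E_\rho$. Its residue field $\kappa_\rho$ is the function field of the torus whose characters are the Laurent monomials of degree $0$ and absolute value $1$. So $\kappa_\rho$ is purely transcendental over $F$. Let $\Gamma_\rho$ be the value group.

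For $U\subseteq\Sigma_\sigma$ open, let $O(U)$ be the ring of rational functions on $\mathbb P_\sigma$ that are regular at the generic point of $\mathbb P_{\sigma(\rho)}$ for all $\rho\in U$. For $f\in O(U)$, the function $\rho\mapsto|f|_\rho$ is continuous on $U$. Let $\cK_\sigma$ be the sheaf of graded algebras associated with the presheaf
\[
U\longmapsto k_*(O(U))\big/\bigl([f]:\ f\in O(U)^\times,\ |f-1|_\rho<1\text{ for all }\rho\in U\bigr).
\]
The stalk of $O$ at $\rho$ is a local ring with residue field $E_\rho$. By continuity, the stalk of $\cK_\sigma$ is the quotient of $k_*(E_\rho)$ by the ideal generated by the principal units. Since $p$ is odd, this quotient is
\[
k_*(\kappa_\rho)\otimes\Lambda(\Gamma_\rho/p);
\]
see \cite{Wad}. Write $\tau_{\le s}$ for the truncation which keeps the homology in degrees $\le s$. By \eqref{eq:stalk}, the map from the constant complex $\tau_{\le s}\BAR_j(k_*(F))$ to $\tau_{\le s}\BAR_j(\cK_\sigma)$ is a quasi-isomorphism of complexes of sheaves.

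We have $O_\sigma\subseteq O(\Sigma_\sigma)$, and the whole construction is compatible with restriction to faces. We thus obtain maps of diagrams indexed by $\sigma$:
\[
\BAR_j(k_*(F))\to\BAR_j(k_*(O_\sigma))\to R\Gamma\bigl(\Sigma_\sigma,\tau_{\le s}\BAR_j(\cK_\sigma)\bigr).
\]
Each $\Sigma_\sigma$ is contractible. So the last diagram is equivalent to the constant diagram $\tau_{\le s}\BAR_j(k_*(F))$, and the composite is the truncation map. After applying $\Tot$, the composite is an isomorphism on $H_i$ for $i\le s$.
\end{proof}

Lemmas \ref{lem:acyclic} and \ref{lem:inject} give $T_{i,j}(F)=0$ for $i\le s$. This completes the induction, and with it the proof of Theorem C.

\subsection{Proof of Theorem A}\label{ssec:proofA}
If $F$ is finite, then $k_*(F)=\Lambda(F)$ and there is nothing to prove. Otherwise, every field $E\supseteq F$ is infinite and has $\ell\in\mathrm{Sc}(E)$. By Theorem \ref{thm:low}, all these fields are polylogarithmic in weights $\le n$. Theorem C gives \eqref{eq:K} for $i\le n$.

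Put $M_b=\Tor_b^{\Lambda(F)}(k,k_*(F))$. For $b\geq1$ we have $M_b=\Tor^{\Lambda(F)}_{b-1}(k,J(F))$, which lies in weights $\geq b+1$. We show by induction that $M_b$ is concentrated in weight $b+1$ for $1\le b\le n-2$.

Consider the spectral sequence \eqref{eq:ss} for $\Lambda(F)\to k_*(F)$. Its abutment is diagonal, so every class in $M_b$ is hit from terms $\Tor_a^{k_*(F)}(k,k)\otimes M_{b'}$ with $a+b'=b+1$ and $b'<b$. By \eqref{eq:K} and the induction hypothesis, these terms have weight at most $b+2$. Since $b+2\le n$, Theorem \ref{thm:low} shows that $M_b$ vanishes in weight $b+2$. This proves \eqref{eq:MK} for $i\le n-3$.\qed

\begin{thebibliography}{MPQT}
\bibitem[BH]{BH} T.~Bachmann and M.~J.~Hopkins, \emph{$\eta$-periodic motivic stable homotopy theory over fields}, arXiv:2005.06778.
\bibitem[CGRR]{CGRR} S.~Charlton, H.~Gangl, D.~Radchenko and D.~Rudenko, \emph{On the Goncharov depth conjecture and polylogarithms of depth two}, Selecta Math. \textbf{30} (2024).
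\bibitem[CMRR]{CMRR} S.~Charlton, A.~Matveiakin, D.~Radchenko and D.~Rudenko, \emph{The Hopf algebra of formal multiple polylogarithms}, arXiv:2411.15071.
\bibitem[CRR]{CRR} S.~Charlton, D.~Radchenko and D.~Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, arXiv:2505.02202.
\bibitem[GKRW]{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.
\bibitem[Gon94]{Gon94} A.~B.~Goncharov, \emph{Polylogarithms and motivic Galois groups}, Motives, Proc. Sympos. Pure Math., vol.~55, Part 2, 1994, 43--96.
\bibitem[Gon19]{Gon19} A.~B.~Goncharov, \emph{Hodge correlators}, J. Reine Angew. Math. \textbf{748} (2019), 1--138.
\bibitem[GRS\O]{GRSO} J.~J.~Guti\'errez, O.~R\"ondigs, M.~Spitzweck and P.~A.~\O stv\ae r, \emph{Motivic slices and coloured operads}, J. Topol. \textbf{5} (2012), 727--755.
\bibitem[Hof00]{Hof} M.~E.~Hoffman, \emph{Quasi-shuffle products}, J. Algebraic Combin. \textbf{11} (2000), 49--68.
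\bibitem[Ker09]{Ker} M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. \textbf{175} (2009), 1--33.
\bibitem[KRS]{KRS} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.
\bibitem[Lev80]{Levin} G.~Levin, \emph{Large homomorphisms of local rings}, Math. Scand. \textbf{46} (1980), 209--215.
\bibitem[Lev08]{Lev} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. \textbf{1} (2008), 217--267.
\bibitem[Mil70]{Mil} J.~Milnor, \emph{Algebraic $K$-theory and quadratic forms}, Invent. Math. \textbf{9} (1970), 318--344.
\bibitem[MPPT]{MPPT} J.~Min\'a\v{c}, M.~Palaisti, F.~W.~Pasini and N.~D.~T\^an, \emph{Enhanced Koszul properties in Galois cohomology}, Res. Math. Sci. \textbf{7} (2020), Paper 10.
\bibitem[MPQT]{MPQT} J.~Min\'a\v{c}, F.~W.~Pasini, C.~Quadrelli and N.~D.~T\^an, \emph{Koszul algebras and quadratic duals in Galois cohomology}, Adv. Math. \textbf{380} (2021), 107569.
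\bibitem[MPW]{MPW} J.~Miller, P.~Patzt and J.~C.~H.~Wilson, \emph{On rank filtrations of algebraic $K$-theory and Steinberg modules}, arXiv:2303.00245.
\bibitem[NS90]{NS} Yu.~P.~Nesterenko and A.~A.~Suslin, \emph{Homology of the general linear group over a local ring, and Milnor's $K$-theory}, Math. USSR-Izv. \textbf{34} (1990), 121--145.
\bibitem[Pos05]{Pos05} L.~Positselski, \emph{Koszul property and Bogomolov's conjecture}, Int. Math. Res. Not. (2005), no.~31, 1901--1936.
\bibitem[Pos14]{Pos14} L.~Positselski, \emph{Galois cohomology of a number field is Koszul}, J. Number Theory \textbf{145} (2014), 126--152.
\bibitem[Pri70]{Pri} S.~B.~Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. \textbf{152} (1970), 39--60.
\bibitem[PV95]{PV} L.~Positselski and A.~Vishik, \emph{Koszul duality and Galois cohomology}, Math. Res. Lett. \textbf{2} (1995), 771--781.
\bibitem[Qua21]{Qua} C.~Quadrelli, \emph{Pro-$p$ groups with few relations and universal Koszulity}, Math. Scand. \textbf{127} (2021).
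\bibitem[Rog92]{Rog} J.~Rognes, \emph{A spectrum level rank filtration in algebraic $K$-theory}, Topology \textbf{31} (1992), 813--845.
\bibitem[Rud21]{Rud21} D.~Rudenko, \emph{The strong Suslin reciprocity law}, Compos. Math. \textbf{157} (2021), 649--676.
\bibitem[Rud23]{Rud23} D.~Rudenko, \emph{On the Goncharov depth conjecture and a formula for volumes of orthoschemes}, J. Amer. Math. Soc. \textbf{36} (2023), 1003--1060.
\bibitem[Sus03]{Sus} A.~Suslin, \emph{On the Grayson spectral sequence}, Proc. Steklov Inst. Math. \textbf{241} (2003), 202--237.
\bibitem[SV00]{SV} A.~Suslin and V.~Voevodsky, \emph{Bloch--Kato conjecture and motivic cohomology with finite coefficients}, The Arithmetic and Geometry of Algebraic Cycles, Kluwer, 2000, 117--189.
\bibitem[Voe11]{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. (2) \textbf{174} (2011), 401--438.
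\bibitem[Wad83]{Wad} A.~R.~Wadsworth, \emph{$p$-Henselian fields: $K$-theory, Galois cohomology, and graded Witt rings}, Pacific J. Math. \textbf{105} (1983), 473--496.
\end{thebibliography}
\end{document}
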